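\documentclass[10pt]{article}
\usepackage{a4wide,amssymb,amsfonts,amsmath}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\def\ra{\rightarrow}
\def\ga{\mathfrak{a}}
\def\gb{\mathfrak{b}}
\def\gm{\mathfrak{m}}
\def\gp{\mathfrak{p}}
\def\gq{\mathfrak{q}}
\def\gP{\mathfrak{P}}
\def\Lg{\mathfrak{g}}
\def\Spec{{\rm Spec}}
\def\Kdim{{\rm Kdim}}
\def\coker{{\rm coker}}
\def\Ext{{\rm Ext}}
\def\End{{\rm End}}
\def\ini{{\rm in}}
\def\sr{{\rm sr}}

\begin{document}

\title{Local-global criteria via semisimple quotient rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Goldie's Theorem attaches a simple Artinian ring, and so a rank function $\rho_\gp$, to each prime ideal $\gp$ of a Noetherian ring $R$. We give three criteria for passing from these rings back to $R$. Let $R$ be a Noetherian algebra of Krull dimension $d<\infty$ over an infinite field, and let $\ga$ be the intersection of its primes of PI degree at most $2d(d+1)$.

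\medskip

{\bf Theorem (The First Criterion)}. {\em Let $F$ and $M$ be finitely generated modules such that $F$ is projective and $\rho_\gp(F)\geq\rho_\gp(M)+1$ for all $\gp\not\supseteq\ga$. Then $M$ is an epimorphic image of $F$ iff $M/\ga M$ is.}

\medskip

Hence, in the theorems of Forster--Swan, Serre and Bass, the dimension of $R$ can be replaced by that of the PI ring $R/\ga$ (or by 1, if that is larger). The Second Criterion concerns unimodular columns. It settles Serre's problem for enveloping algebras: for every finite dimensional complex Lie algebra $\Lg$, all finitely generated projective $U(\Lg)$-modules of rank at least 2 are free. The Third Criterion shows that a simple Noetherian ring of finite global dimension with infinite centre is Morita equivalent to a domain.

$${\bf Contents}$$
\begin{enumerate}
\item Introduction.
\item Preliminaries.
\item Leading terms and general position.
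\item The First Criterion (for epimorphisms).
\item The Second Criterion (for unimodular columns) and enveloping algebras.
\item The Third Criterion (for Morita equivalence to a domain).
\end{enumerate}
\end{abstract}

\section{Introduction}

Modules are left modules, Noetherian means left and right Noetherian, and `f.g.' stands for finitely generated. We use the following notation.
\begin{itemize}
\item $K$ is an infinite field, $R$ is a Noetherian $K$-algebra, $\Kdim(R)$ is its left Krull dimension in the sense of Gabriel and Rentschler, and $\sr(R)$ is its stable rank.
\item For a prime ideal $\gp$, $Q_\gp$ is the simple Artinian quotient ring of $R/\gp$ and $Z_\gp$ is the centre of $Q_\gp$. The {\em degree} of $\gp$ is $\sqrt{\dim_{Z_\gp}Q_\gp}$. It is infinite unless $R/\gp$ is a PI ring.
\item $\rho_\gp(M):={\rm length}(Q_\gp\otimes_RM)/{\rm length}(Q_\gp)$ is the {\em rank} of a f.g. module $M$ at $\gp$.
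\item If $d=\Kdim(R)<\infty$, an ideal is {\em admissible} if it lies in every prime of degree $\leq 2d(d+1)$. The largest admissible ideal is $\ga_R$. So $R/\ga_R$ is a PI ring, and it is zero if $R$ has no nonzero PI factor ring.
\end{itemize}

{\bf Three criteria for passing from the quotient rings back to the ring}. Goldie's Theorem \cite{Goldie} and the criteria of Bavula \cite{Bavula} say when a semisimple quotient ring exists. Bavula's criteria show that the question is local: it is decided by simple Artinian rings, one prime at a time. One reason for constructing these rings is to do linear algebra in them and then return to $R$. This paper is about the return step. If a module has $n$ generators, or a free summand, over every $Q_\gp$, does it have them over $R$? If the quotient ring of a simple ring $R$ is an $n\times n$ matrix ring, how much of the matrix structure is present in $R$?

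The general answer to the first question has been the following theorem.

\begin{theorem}\label{St}
{\bf (Stafford \cite{St81}; see also \cite[Chapter 11]{MR})} Let $A$ be a Noetherian ring with $\Kdim(A)\leq c<\infty$.
\begin{enumerate}
\item Every f.g. module $M$ is generated by $c+\max_\gp\lceil\rho_\gp(M)\rceil$ elements.
\item A f.g. projective module of rank $\geq c+1$ at every prime has $A$ as a direct summand.
\item $\sr(A)\leq c+1$.
\end{enumerate}
\end{theorem}

For commutative rings the summand $c$ is needed. The First Criterion shows that everything beyond a summand 1 is caused by a single PI factor ring.

\begin{itemize}
\item ({\bf Theorem \ref{First}, The First Criterion}) {\em Let $\Kdim(R)<\infty$ and let $\ga$ be admissible. Let $F$ and $M$ be f.g. modules such that $F$ is projective and $\rho_\gp(F)\geq\rho_\gp(M)+1$ for all primes $\gp\not\supseteq\ga$. Then every epimorphism $F\ra M/\ga M$ lifts to an epimorphism $F\ra M$.}
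\end{itemize}

In particular, the conclusions of Theorem \ref{St} hold for $R$ when $c$ is the larger of 1 and the {\em classical} Krull dimension of $R/\ga_R$ (Corollary \ref{classical}).

\begin{itemize}
\item ({\bf Theorem \ref{Second}, The Second Criterion}) {\em Let $\Kdim(R)<\infty$ and let $\ga$ be admissible. A unimodular column of length $\geq3$ over $R$ can be reduced to $(1,0,\ldots,0)^T$ by elementary operations iff its image over $R/\ga$ can.}
\end{itemize}

This extends the Quillen--Suslin Theorem from polynomial rings to enveloping algebras, with the unavoidable exception of rank one.

\begin{itemize}
\item ({\bf Theorem \ref{Env}}) {\em Let $\Lg$ be a finite dimensional Lie algebra over an algebraically closed field of characteristic zero. Every f.g. projective $U(\Lg)$-module of rank $\geq2$ is free. If $\Lg=[\Lg,\Lg]\neq0$, then $\sr(U(\Lg))=2$.}
\end{itemize}

The Third Criterion answers the second question. It is a Wedderburn theorem for the order itself.

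\begin{itemize}
\item ({\bf Theorem \ref{Third}, The Third Criterion}) {\em Let $R$ be a simple Noetherian ring with infinite centre and quotient ring $Q$. Suppose that its Krull dimension or its global dimension is finite. Then $R$ is Morita equivalent to a domain iff the map $K_0(R)\ra K_0(Q)$ is onto. This is always so if the global dimension is finite.}
\end{itemize}

Section \ref{PRE} collects facts about ranks. Section \ref{LEAD} contains the general position argument on which the proofs rest. The three criteria are proved in Sections \ref{FIRST}, \ref{SECOND} and \ref{THIRD}.

The idea is to perturb a homomorphism by a linear combination of other homomorphisms, with central variables $t_1,\ldots,t_n$ as coefficients. The perturbation is built so that the leading terms of its image contain many monomials in disjoint sets of variables. The cokernel then has dimension less than $n$, and it vanishes when the variables are given suitable values in $K$. Both the infinite field and the finite dimension are used at this point, and nothing is claimed without them.

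\medskip

{\bf Earlier results}. Bounds that do not depend on the Krull dimension are known for special rings. The model is Stafford's work on the Weyl algebras \cite{St78W}. Coutinho and Holland \cite{CH} treated rings of differential operators, and Artamonov \cite{Art} treated generic quantum polynomial rings. For an arbitrary $\Lg$, Theorem \ref{St} gives the freeness of projective $U(\Lg)$-modules of rank greater than $\Kdim(U(\Lg))$. In the other direction, Stafford \cite{St85} found a non-free stably free module of rank one for every non-abelian $\Lg$. Theorem \ref{Env} covers all the ranks in between.

A simple Noetherian ring need not be Morita equivalent to a domain. Stafford \cite{St78M} showed this for a ring of Zalesskii and Neroslavskii, which has infinite global dimension. The answer is positive in global dimension $\leq2$ (Faith and Michler, see \cite{CF}), and for rings of finite global dimension and Krull dimension one \cite{St79}. To the best of our knowledge, the general case of finite global dimension has not been settled in the literature, even in characteristic zero.

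General linear combinations and degeneration to leading terms are standard tools of commutative algebra. The reduction of splitting problems to the generation of torsion modules follows \cite{St78W}. The use of the patch topology comes from \cite{St81} and \cite[Chapter 16]{GW}.

\section{Preliminaries}\label{PRE}

Standard facts about Goldie rings, PI rings and Krull dimension can be found in \cite{GW} and \cite{MR}.

\medskip

{\bf Ranks}. Let $A$ be a prime Noetherian ring with quotient ring $Q$. We write $\rho$ for the rank at the zero ideal. It is additive on exact sequences and vanishes exactly on torsion modules. Two f.g. torsionfree modules of equal rank embed in each other \cite[Chapter 7]{GW}. We use this in the following form.

\begin{lemma}\label{clear}
Let $V$ be a f.g. $A$-module and $W=Q\otimes_AV$. Every f.g. $A$-submodule of $W$ is carried into the image of $V$ by an automorphism of the $Q$-module $W$.
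\end{lemma}

{\it Proof}. Enlarge the submodule so that it spans $W$, embed it in the image of $V$, and tensor the embedding with $Q$. $\Box$

\begin{lemma}\label{semi}
Let $z$ be a nonzero central element of $A$ such that $A/zA$ is a prime ring. For every f.g. $A$-module $C$, $\rho(C)\leq\rho_{zA}(C)$.
\end{lemma}

{\it Proof}. Put $\chi(C)=\rho_{zA}(C/zC)-\rho_{zA}(\ker(z|_C))$. By the Snake Lemma, $\chi$ is additive. It vanishes on modules killed by $z$, hence on modules killed by a power of $z$. Factoring out the largest such submodule, we see that $\chi\geq0$ on all f.g. modules. Choose integers $a\geq0$ and $b\geq1$ with $Q\otimes C^b\simeq Q^a$. Then $A^a$ embeds in $C^b$, and so $b\chi(C)\geq\chi(A^a)=a$. Therefore $\rho(C)=a/b\leq\chi(C)\leq\rho_{zA}(C)$. $\Box$

\medskip

{\bf The patch topology}. For a prime $\gp$ of a Noetherian ring and an ideal $\gb\supsetneq\gp$, put
$$S(\gp,\gb):=\{\gq\ {\rm prime}\,|\,\gq\supseteq\gp,\ \gq\not\supseteq\gb\}.$$
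These sets form a base of open neighbourhoods of $\gp$ in the {\em patch topology}. The set of primes not containing a given ideal is open and closed.

\begin{theorem}\label{patch}
{\rm (\cite{St81}, \cite[Chapter 16]{GW})} The prime spectrum of a Noetherian ring is compact in the patch topology. For every f.g. module $M$, the function $\gp\mapsto\rho_\gp(M)$ is continuous.
\end{theorem}

{\bf Primes of polynomial rings}. Let $Q$ be a simple Artinian ring with centre $Z$, and let $E$ be a f.g. field extension of $Z$. Then $Q_E:=Q\otimes_ZE$ is a simple Noetherian ring. For a $Q$-module $W$, put $W_E:=W\otimes_ZE$. Regular elements of $Q_E$ remain regular when $E$ is enlarged, so enlarging $E$ does not change ranks.

Write $R[t]=R[t_1,\ldots,t_n]$. A {\em point} is a triple $(\gq,E,\lambda)$, where $\gq$ is a prime of $R$, $E$ is a f.g. field extension of $Z_\gq$, and $\lambda\in E^n$. It defines a homomorphism $R[t]\ra(Q_\gq)_E$, $t\mapsto\lambda$, whose kernel $\gP$ is a prime with $\gP\cap R=\gq$. For a f.g. $R[t]$-module $C$, the number $\rho_\gP(C)$ is the rank of the {\em fibre} $(Q_\gq)_E\otimes_{R[t]}C$. Every prime of $R[t]$ comes from a point with $E=Z_\gq(\lambda)$. Indeed, the primes over $\gq$ correspond by localization to the primes of $Q_\gq[t]$, and these correspond to the primes of $Z_\gq[t]$.

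The next lemma is the only place where the degree of a prime is used.

\beg{lemma}\label{endo}
Let $Q$ be a simple Artinian ring with infinite centre $Z$ and $\dim_ZQ\geq e^2$, where $e$ is a positive integer. Every f.g. $Q$-module $W$ has an endomorphism $x$ such that
$$\rho(W_E/f(x)W_E)\leq\deg(f)/e$$
for all f.g. field extensions $E$ of $Z$ and all nonzero $f\in E[X]$.
\end{lemma}

{\it Proof}. We may assume that $W\neq0$. Since $E$ may be enlarged until $f$ splits, it is enough to treat $f=X-\alpha$.

Suppose that $\dim_ZQ=\delta^2<\infty$. Then $\End_Q(W)$ is a central simple $Z$-algebra. As $Z$ is infinite, it contains an element $x$ with separable reduced characteristic polynomial. For large $E$, the module $W_E$ is a direct sum of simple modules of rank $1/\delta$, on which $x$ acts by distinct scalars. The inequality follows.

Suppose that $\dim_ZQ=\infty$. Then $\End_Q(W)$ is a matrix ring over a division ring $D$ which is infinite dimensional over its centre $Z$. By the theorem of Jacobson and Kaplansky, $D$ is not algebraic of bounded degree. So there is $x\in D$ with $h:=[Z(x):Z]\geq e\rho(W)$. The module $W_E$ is free over the commutative ring $Z(x)\otimes_ZE$.

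If $h=\infty$, this ring is a domain. Then $x-\alpha$ is injective on $W_E$, and its cokernel has rank zero. If $h<\infty$, enlarge $E$ so that the minimal polynomial of $x$ is $\prod_{i=1}^h(X-\alpha_i)$. By freeness, $W_E$ has a filtration with the $h$ factors $W_E/(x-\alpha_i)W_E$. The $\alpha_i$ are conjugate over $Z$, so these factors have the same rank, namely $\rho(W)/h\leq1/e$. For all other $\alpha$, the map $x-\alpha$ is invertible. $\Box$

\section{Leading terms and general position}\label{LEAD}

Monomials in $t_1,\ldots,t_n$ are ordered by the graded reverse lexicographic order with $t_1>\cdots>t_n$. We use the following property of this order.

\medskip

$(*)$ {\em A monomial in $t_1,\ldots,t_q$ is larger than every monomial of smaller degree, and larger than every monomial of the same degree that involves some $t_i$ with $i>q$.}

\medskip

Let $V$ be a f.g. $R$-module and let $L$ be an $R[t]$-submodule of $V[t]$. For a monomial $\mu$, let $L_\mu$ consist of zero and the leading coefficients of the elements of $L$ with leading monomial $\mu$. Then $\ini(L):=\bigoplus_\mu L_\mu\mu$ is an $R[t]$-submodule of $V[t]$. For an $R[t]$-module $C$ and $\lambda\in K^n$, put $C(\lambda):=C/\sum_i(t_i-\lambda_i)C$. Given an ideal $\gb$ of $R$, a module is {\em $\gb$-torsion} if each of its elements is killed by a power of $\gb$.

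\medskip

{\it Definition}. Let $d=\Kdim(R)<\infty$. The module $V[t]/L$ is {\em thin off $\gb$} if there is a monomial ideal $\gm$ of $K[t]$ such that
$$\dim K[t]/\gm<n-d\quad{\rm and}\quad\gb V\gm\subseteq\ini(L).$$
The dimension of zero is $-\infty$. The inequality holds, for instance, if $\gm$ is generated by $d+1$ monomials in pairwise disjoint sets of variables.

\begin{proposition}\label{spec}
Let $\Kdim(R)=d<\infty$, and let $C_1,\ldots,C_s$ be $R[t]$-modules such that $C_i$ is thin off $\gb_i$. Then there is $\lambda\in K^n$ such that $C_i(\lambda)$ is $\gb_i$-torsion for all $i$.
\end{proposition}

{\it Proof}. The $\gb$-torsion $R[t]$-modules form a localizing subcategory. Let $\Kdim_\gb$ denote Krull dimension in the quotient category. So $\Kdim_\gb(C)$ is the deviation of the poset of those submodules $C'$ for which $C/C'$ has no nonzero $\gb$-torsion submodule. It equals $-\infty$ iff $C$ is $\gb$-torsion.

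{\em Step 1: If $C=V[t]/L$ is thin off $\gb$, then $\Kdim_\gb(C)<n$.} Let $L\subseteq L'\subseteq L''$ be submodules of $V[t]$. The $R$-module $L''/L'$ has a well-ordered ascending filtration with factors $L''_\mu/L'_\mu$. Hence it is $\gb$-torsion whenever $\ini(L'')/\ini(L')$ is. So passing to leading terms preserves strict inclusions in the quotient category, and
$$\Kdim_\gb(C)\leq\Kdim_\gb(V[t]/\ini(L))\leq\Kdim(V\otimes_KK[t]/\gm).$$
The second inequality holds because $\gb$ kills $(V\gm+\ini(L))/\ini(L)$. The module $K[t]/\gm$ has a finite filtration whose factors are polynomial rings in fewer than $n-d$ of the variables. Adjoining one variable raises the Krull dimension of a nonzero Noetherian module by one. Therefore the last dimension is less than $n$.

{\em Step 2: Specialization.} Let $C$ be a f.g. $R[t]$-module. The kernels of the maps $t_n-\alpha$ on $C$, where $\alpha\in K$, are independent submodules. So $t_n-\alpha$ is injective on $C$ for all but finitely many $\alpha$. For such an $\alpha$, all the factors of the descending chain $(t_n-\alpha)^jC$ are isomorphic, whence
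$$\Kdim_\gb(C/(t_n-\alpha)C)\leq\Kdim_\gb(C)-1.$$
As $K$ is infinite, one value $\alpha=\lambda_n$ works for all the $C_i$. Repeat the argument over $R[t_1,\ldots,t_{n-1}]$, and so on. By Step 1, after $n$ steps we have $\Kdim_{\gb_i}(C_i(\lambda))<0$ for all $i$. $\Box$

\medskip

The next two results produce thin modules. The first gives one monomial and the second gives many.

\begin{lemma}\label{block}
Let $R$ be prime, $J$ be a left ideal and $V$ be a f.g. module with $\rho(J)>\rho(V)$. There are elements $y_1,\ldots,y_m\in V$ with $m\geq1$, a nonzero ideal $\gb$ and a monomial $\mu$ in $t_1,\ldots,t_m$ such that
$$\gb V\mu\subseteq\ini\Big(J[t_1,\ldots,t_m]\cdot\sum_{i=1}^mt_iy_i\Big).$$
\end{lemma}

{\it Proof}. For a non-empty tuple $y=(y_1,\ldots,y_m)$, put $Y=\sum t_iy_i$ and $L=J[t]Y$. The submodules $L_\mu$ of $V$ form a directed family. So their union $V(y)$ equals $L_\mu$ for some $\mu$.

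Append an element $v\in V$ to the tuple. If $a\in J[t_1,\ldots,t_m]$ is homogeneous and $aY\neq0$, then $aY$ and $a(Y+t_{m+1}v)$ have the same leading term, by $(*)$. As $L$ is graded, it follows that $V(y)\subseteq V(y,v)$. Choose $y$ so that $V(y)$ is maximal. Then $V(y,v)=V(y)$ for all $v$.

The map $a\mapsto aY$ sends the component of degree $l$ of $J[t]$ to the component of degree $l+1$ of $V[t]$. These components have ranks
$$\rho(J)\binom{l+m-1}{m-1}\quad{\rm and}\quad\rho(V)\binom{l+m}{m-1},$$
and the first is the larger for $l\gg0$. So $aY=0$ for some nonzero $a\in J[t]$. Let $a_0$ be the leading coefficient of $a$. For every $v\in V$, we have $a(Y+t_{m+1}v)=t_{m+1}av$, and therefore $a_0v\in V(y,v)=V(y)$. Take $\gb=Ra_0R$. $\Box$

\begin{proposition}\label{blocks}
Let $R$ be prime, $r\geq1$, $I$ be a nonzero left ideal and $V$ be a f.g. module with $\rho(I)\geq2r\rho(V)$. There are elements $x_1,\ldots,x_m\in V$, a nonzero ideal $\gb$, and monomials $\mu_1,\ldots,\mu_r$ in pairwise disjoint subsets of $\{t_1,\ldots,t_m\}$ with the following property. For any further elements $x_{m+1},\ldots,x_n\in V$ and any homomorphism $\gamma:I\ra V$, the image $L$ of the $R[t]$-linear map
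$$I[t]\ra V[t],\quad a\mapsto\gamma(a)+a\sum_{i=1}^nt_ix_i,$$
satisfies $\gb V\mu_j\subseteq\ini(L)$ for $j=1,\ldots,r$.
\end{proposition}

{\it Proof}. We choose the $x_i$ in $r$ consecutive blocks. At the same time we construct nonzero left ideals $I=I_1\supseteq\cdots\supseteq I_r$ such that $I_j$ kills the first $j-1$ blocks and
$$\rho(I_j)\geq2(r-j+1)\rho(V).$$

Suppose that $I_j$ is given. If $\rho(V)=0$, put $u_j=1$. If $\rho(V)>0$, choose an idempotent $f$ of the quotient ring $Q$ such that $Qf\subseteq QI_j$ and $Qf$ has rank $2\rho(V)$. Put $u_j=fc$, where $c\in R$ is regular and $fc\in R$. Then both $Ru_j$ and $I_ju_j$ have rank $2\rho(V)$. In either case, $\rho(I_ju_j)>\rho(V)$.

Apply Lemma \ref{block} to $J=I_ju_j$, using the next unused variables. We obtain elements $y_i$, an ideal $\gb_j$ and a monomial $\mu_j$. The $j$'th block consists of the elements $x_i=u_jy_i$. Let $I_{j+1}$ be the annihilator of this block in $I_j$. If $\rho(V)=0$, then $I_{j+1}$ is essential in $I_j$. Otherwise it contains the annihilator of $u_j$ in $I_j$, and so $\rho(I_{j+1})\geq\rho(I_j)-2\rho(V)$. Thus the construction continues while $j<r$.

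Let $a$ be a homogeneous polynomial in the variables of the $j$'th block, with coefficients in $I_j$. The earlier blocks contribute nothing to the image of $a$. If the contribution $au_j\sum t_iy_i$ of the $j$'th block is nonzero, then it supplies the leading term, by $(*)$. Hence $\gb_jV\mu_j\subseteq\ini(L)$. Take $\gb=\bigcap_j\gb_j$. $\Box$

\section{The First Criterion (for epimorphisms)}\label{FIRST}

Throughout this section, $d=\Kdim(R)<\infty$, $\ga$ is an admissible ideal, and $\varepsilon:=1/(2d+2)$. The second statement of the next theorem is the form that is needed in Section \ref{SECOND}.

\begin{theorem}\label{First}
{\bf (The First Criterion)} Let $F$ and $M$ be f.g. modules such that $F$ is projective and $\rho_\gp(F)\geq\rho_\gp(M)+1$ for all primes $\gp\not\supseteq\ga$.
\begin{enumerate}
\item Every epimorphism $F\ra M/\ga M$ lifts to an epimorphism $F\ra M$. So $M$ is an epimorphic image of $F$ iff $M/\ga M$ is.
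\item Let $\varphi:F\ra M$ be a homomorphism, and let $M'\subseteq\ga M$ be a submodule with $\varphi(F)+M'=M$. Then $\varphi+\psi$ is an epimorphism for some $\psi:F\ra M'$.
\end{enumerate}
\end{theorem}

The proof has two parts. Proposition \ref{almost} makes the rank of a cokernel small at all primes not containing $\ga$. Proposition \ref{small} then generates such a cokernel by one element.

\begin{proposition}\label{almost}
Let $F$ and $M$ be f.g. modules such that $F$ is projective and $\rho_\gp(F)\geq\rho_\gp(M)$ for all $\gp\not\supseteq\ga$. Let $\varphi:F\ra M$ be a homomorphism, and let $M'$ be a submodule with $\varphi(F)+M'=M$. Then there is $\psi:F\ra M'$ such that
$$\rho_\gp(\coker(\varphi+\psi))<\varepsilon\quad{\rm for\ all}\ \gp\not\supseteq\ga.$$
\end{proposition}

{\it Proof}. {\em Step 1: A family of maps attached to one prime.} Fix $\gp\not\supseteq\ga$. Let $\overline M=M/\gp M$, let $V$ be the image of $M'$ in $\overline M$, and put $W=Q_\gp\otimes V$. The map $\overline\varphi:F\ra\overline M/V$ induced by $\varphi$ is onto. So the kernel $F_0$ of $Q_\gp\otimes\overline\varphi$ has rank
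$$\rho_\gp(F)-\rho_\gp(M)+\rho(W)\geq\rho(W).$$
Choose a homomorphism $\sigma:Q_\gp\otimes F\ra W$ with $\sigma(F_0)=W$.

The degree of $\gp$ is at least $e:=2d(d+1)+1$. Let $x$ be the endomorphism of $W$ given by Lemma \ref{endo}. By Lemma \ref{clear}, there is an automorphism $\theta$ of $W$ such that the maps $\theta x^j\sigma$, $0\leq j\leq d$, send $F$ into the image of $V$. Since $F$ is projective, they are induced by homomorphisms $\psi_0,\ldots,\psi_d:F\ra M'$. Let $C$ be the cokernel of the $R[t_0,\ldots,t_d]$-linear map
$$\Big(\overline\varphi,\ \sum_{j=0}^dt_j\psi_j\Big):F[t_0,\ldots,t_d]\ra(\overline M/V\oplus V)[t_0,\ldots,t_d].$$
At a point $(\gp,E,\lambda)$ with $\lambda\neq0$, the fibre of $C$ is $W_E/\theta f(x)W_E$, where $f=\sum\lambda_jX^j$. Its rank is at most $d/e<\varepsilon$.

{\em Step 2: There is an ideal $\gb\supsetneq\gp$ such that the fibre of $C$ has rank $<\varepsilon$ at every point $(\gq,E,\lambda)$ with $\gq\in S(\gp,\gb)$ and $\lambda\neq0$.} Consider the primes $\gP$ of $R[t_0,\ldots,t_d]$ that do not contain all the $t_j$ and satisfy $\rho_\gP(C)\geq\varepsilon$. By Theorem \ref{patch}, they form a compact set. So there are finitely many of them, $\gP_1,\ldots,\gP_k$, such that each of the others contains one of these. Since $\gp C=0$, Step 1 shows that $\gP_i\cap R\supsetneq\gp$. Take $\gb=R\cap\gP_1\cap\cdots\cap\gP_k$.

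{\em Step 3: The total family.} By compactness, the primes not containing $\ga$ are covered by finitely many of the sets $S(\gp_i,\gb_i)$ obtained in Step 2. Denote the corresponding maps and cokernels by $\psi_{ij}$ and $C_i$. Let $t=(t_{ij})$ be distinct variables, $n$ in all, and put
$$\Phi=\varphi+\sum_{i,j}t_{ij}\psi_{ij}:F[t]\ra M[t],$$
$${\cal B}=\{\gP\in\Spec(R[t])\,|\,\gP\not\supseteq\ga,\ \rho_\gP(\coker\,\Phi)\geq\varepsilon\}.$$

{\em Claim. Let $\gP\in{\cal B}$ come from the point $(\gq,E,\lambda)$, where $E=Z_\gq(\lambda)$. Then $E$ has transcendence degree at most $n-d-1$ over $Z_\gq$.}

Put $Q=Q_\gq$ and $Z=Z_\gq$, and fix $i$ with $\gq\in S(\gp_i,\gb_i)$. It suffices to show that $\lambda_{i0},\ldots,\lambda_{id}$ are algebraic over the field $E_0$ generated over $Z$ by the other coordinates of $\lambda$.

Suppose that one of them is not. Extend it to a transcendence basis of $E$ over $E_0$. Then $E$ is a function field in one variable over the field generated by $E_0$ and the rest of the basis. Let ${\cal O}\subseteq E$ be the discrete valuation ring at a pole of the chosen coordinate, and let $\overline E$ be its residue field. The ring ${\cal O}$ contains $E_0$ and is a localization of a f.g. $Z$-algebra. There is an element $\tau$ of its maximal ideal such that all the $\tau\lambda_{ij}$, $0\leq j\leq d$, lie in ${\cal O}$, and their residues $\nu_j$ are not all zero.

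Let $W'$ be the image of $Q\otimes M'$ in $Q\otimes M$, and let $F'\subseteq Q\otimes F$ be the preimage of $W'$ under $Q\otimes\varphi$. Since $\varphi(F)+M'=M$, the fibre of $\coker\,\Phi$ at our point is the cokernel of
$$\tau\Phi(\lambda):F'_E\ra W'_E.$$
This map is defined over the prime Noetherian ring $Q\otimes_Z{\cal O}$. Its reduction is
$$\sum_j\nu_j\psi_{ij}:F'_{\overline E}\ra W'_{\overline E}.$$
Let $\overline M$ and $V$ be the modules of Step 1 for $\gp_i$. Then $Q\otimes(\overline M/V)=(Q\otimes M)/W'$, and $Q\otimes V$ maps onto $W'$. So the cokernel of the reduction is an epimorphic image of the fibre of $C_i$ at $(\gq,\overline E,\nu)$. By Step 2, its rank is less than $\varepsilon$. By Lemma \ref{semi}, $\rho_\gP(\coker\,\Phi)<\varepsilon$. This contradiction proves the Claim.

{\em Step 4: For every $\gP\in{\cal B}$, the module $R[t]/\gP$ is thin off an ideal $\gb_\gP\supsetneq\gP\cap R$.} Keep the notation of the Claim. Let $\gm$ be the ideal of leading terms of the kernel of $Z[t]\ra E$, viewed as a monomial ideal of $K[t]$. Passing to leading terms preserves dimension, so $\dim K[t]/\gm<n-d$. Each of the finitely many monomial generators $\mu$ of $\gm$ is the leading monomial of a polynomial in this kernel. Clearing its denominators in $Q$ and lifting it to $R[t]$, we see that the two-sided ideal $\gP_\mu$ properly contains $\gq$. Let $\gb_\gP$ be the intersection of these ideals $\gP_\mu$.

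{\em Step 5: Specialization.} The set ${\cal B}$ is compact. So it is covered by finitely many sets $S(\gP,\gP+\gb_\gP[t])$ with $\gP\in{\cal B}$. By Proposition \ref{spec}, there is $\lambda\in K^n$ such that $(R[t]/\gP)(\lambda)$ is $\gb_\gP$-torsion for each of these $\gP$.

Suppose that $\rho_\gq(\coker\,\Phi(\lambda))\geq\varepsilon$ for a prime $\gq\not\supseteq\ga$. The kernel of $R[t]\ra R/\gq$, $t\mapsto\lambda$, belongs to ${\cal B}$, and so to one of the chosen sets. Then $R/\gq$ is an epimorphic image of $(R[t]/\gP)(\lambda)$, while $\gb_\gP\not\subseteq\gq$. This is impossible. So $\psi=\Phi(\lambda)-\varphi$ has the required property. $\Box$

\begin{proposition}\label{small}
Let $M$ be a f.g. module with $\rho_\gp(M)\leq\varepsilon$ for all $\gp\not\supseteq\ga$. Suppose that $M=Rv+M'$, where $v\in M$ and $M'\subseteq\ga M$ is a submodule. Then $M=R(v+x)$ for some $x\in M'$.
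\end{proposition}

{\it Proof}. Fix $\gp\not\supseteq\ga$. Let $\overline v$ and $V$ be the images of $v$ and $M'$ in $M/\gp M$, and put $I=\{a\in R/\gp\,|\,a\overline v\in V\}$. Then $(R/\gp)/I\simeq(M/\gp M)/V$. Hence, over $R/\gp$,
$$\rho(I)=1-\rho_\gp(M)+\rho(V)\geq(2d+1)\rho_\gp(M)+\rho(V)\geq2(d+1)\rho(V),$$
and $I\neq0$. Apply Proposition \ref{blocks} to $R/\gp$ with $r=d+1$. After lifting, we get a finite list of elements of $M'$ and an ideal $\gb\supsetneq\gp$.

Finitely many of the resulting sets $S(\gp_i,\gb_i)$ cover the primes not containing $\ga$. Let $x_1,\ldots,x_n$ be the concatenation of their lists, and put
$$C=M[t]\Big/R[t]\Big(v+\sum_{j=1}^nt_jx_j\Big).$$
For a fixed $i$, renumber the variables so that those of the $i$'th list come first. With $I$ and $V$ formed for $\gp_i$,
$$C/\gp_iC\simeq V[t]\Big/I[t]\Big(\overline v+\sum_jt_j\overline x_j\Big).$$
By Proposition \ref{blocks}, with $\gamma(a)=a\overline v$, this module is thin off $\gb_i$. The numbering of the variables may depend on $i$, because it does not affect the dimension bound in Step 1 of the proof of Proposition \ref{spec}. So there is $\lambda\in K^n$ such that $C(\lambda)/\gp_iC(\lambda)$ is $\gb_i$-torsion for all $i$.

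Suppose that $C(\lambda)\neq0$, and let $\gq$ be the annihilator of a simple factor module of it. Since $M'\subseteq\ga M$, we have $C(\lambda)=\ga C(\lambda)$, and so $\gq\not\supseteq\ga$. Hence $\gq\in S(\gp_i,\gb_i)$ for some $i$. The simple module is then $\gb_i$-torsion, which contradicts $\gb_i\not\subseteq\gq$. Therefore $C(\lambda)=0$, and we take $x=\sum\lambda_jx_j$. $\Box$

\medskip

{\bf Proof of Theorem \ref{First}}. Statement 1 follows from statement 2 with $M'=\ga M$, as $F$ is projective.

To prove statement 2, apply Proposition \ref{almost} to the map $(\varphi,0):F\ra M\oplus R$ and the submodule $M'\oplus R$. We get a map $(\varphi',\pi):F\ra M\oplus R$ such that $\varphi'-\varphi$ takes values in $M'$, and the cokernel $T$ has rank $<\varepsilon$ at all $\gp\not\supseteq\ga$. Since $\varphi'(F)+M'=M$, the module $T$ is generated by the images of $(0,1)$ and $M'$. The image of $M'$ lies in $\ga T$. By Proposition \ref{small}, there is $x\in M'$ such that
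$$M\oplus R=(\varphi',\pi)(F)+R(x,1).$$
Apply the epimorphism $M\oplus R\ra M$, $(m,a)\mapsto m-ax$, which kills $R(x,1)$. We see that $u\mapsto\varphi'(u)-\pi(u)x$ maps $F$ onto $M$. $\Box$

\begin{corollary}\label{classical}
Let $c$ be the larger of $1$ and the classical Krull dimension of $R/\ga_R$. Then statements 1--3 of Theorem \ref{St} hold for $R$ with this value of $c$.
\end{corollary}

{\it Proof}. The Krull dimension of the Noetherian PI ring $R/\ga_R$ equals its classical Krull dimension. So Theorem \ref{St} applies to $R/\ga_R$. Statements 1 and 2 assert the existence of epimorphisms from projective modules, and these lift to $R$ by Theorem \ref{First}.(1). Statement 3 follows from Theorem \ref{Second}.(1) below. $\Box$

\medskip

The summand 1 in Theorem \ref{First} cannot be omitted. For the first Weyl algebra in characteristic zero, $\ga_R=R$, and there are non-principal left ideals.

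\section{The Second Criterion (for unimodular columns) and enveloping algebras}\label{SECOND}

A column $(a_1,\ldots,a_m)^T$ is {\em unimodular} if $\sum Ra_i=R$. We call it {\em elementary} if it lies in the orbit of $(1,0,\ldots,0)^T$ under the group $E_m(R)$ generated by the elementary matrices.

\begin{theorem}\label{Second}
{\bf (The Second Criterion)} Let $\Kdim(R)<\infty$ and let $\ga$ be an admissible ideal.
\begin{enumerate}
\item For $n\geq2$, $\sr(R)\leq n$ iff $\sr(R/\ga)\leq n$.
\item A unimodular column over $R$ of length $\geq3$ is elementary iff its image over $R/\ga$ is elementary.
\end{enumerate}
\end{theorem}

{\it Proof}. Both properties pass to factor rings, so only the implications $(\Leftarrow)$ need proof. Let $(a_1,\ldots,a_{n+1})^T$ be unimodular, where $n\geq2$, and put $L=\sum_{i\leq n}Ra_i$.

{\em Claim. If $L+\ga=R$, then $\sum_{i\leq n}R(a_i+b_ia_{n+1})=R$ for some $b_i\in\ga$.}

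Indeed, $\ga=\ga L+\ga a_{n+1}$, and so $R=L+\ga a_{n+1}$. Now apply Theorem \ref{First}.(2) with $F=R^n$, $M=R$ and $M'=\ga a_{n+1}$.

1. If $\sr(R/\ga)\leq n$, we can add left multiples of $a_{n+1}$ to $a_1,\ldots,a_n$ so that $L+\ga=R$. Then the Claim applies.

2. Elementary matrices lift from $R/\ga$ to $R$. So we may assume that the column is congruent to $(1,0,\ldots,0)^T$ modulo $\ga$. By the Claim, elementary operations make its first $n$ entries unimodular. Further operations make the last entry equal to 1, and such a column is elementary. $\Box$

\begin{theorem}\label{Env}
Let $\Lg$ be a finite dimensional Lie algebra over an algebraically closed field $K$ of characteristic zero, and let $U=U(\Lg)$.
\begin{enumerate}
\item Every unimodular column over $U$ of length $\geq3$ is elementary.
\item Every f.g. projective $U$-module of rank $\geq2$ is free.
\item $\sr(U)\leq\max\{2,\,1+\dim\Lg/[\Lg,\Lg]\}$. If $\Lg=[\Lg,\Lg]\neq0$, then $\sr(U)=2$.
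\end{enumerate}
\end{theorem}

{\it Proof}. The algebra $U$ is a Noetherian domain of Krull dimension $d\leq\dim\Lg$. We first find an admissible ideal. Let $\mathfrak r$ be the solvable radical of $\Lg$. The ideal $[\Lg,\mathfrak r]$ kills every finite dimensional simple module. Moreover, $\Lg/[\Lg,\mathfrak r]=\mathfrak s\times\mathfrak z$, where $\mathfrak s$ is semisimple and $\mathfrak z$ is abelian of dimension $l=\dim\Lg/[\Lg,\Lg]$. Put $A=U(\mathfrak z)=K[z_1,\ldots,z_l]$.

The Lie algebra $\mathfrak s$ has only finitely many simple modules of dimension $\leq2d(d+1)$. Let $k_1,\ldots,k_s$ be their dimensions. By the Density Theorem, they give an epimorphism
$$U\ra U(\mathfrak s)\otimes A\ra\prod_{i=1}^sM_{k_i}(A).$$
Let $\ga$ be its kernel. If $\gp$ is a prime of degree $\leq2d(d+1)$, then $U/\gp$ is an affine prime PI algebra. So $\gp$ is an intersection of annihilators of simple modules of dimension $\leq2d(d+1)$ \cite[Section 13.10]{MR}. On each of these modules $\mathfrak z$ acts by scalars, so each is simple over $\mathfrak s$ and is killed by $\ga$. Thus $\ga$ is admissible.

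1. By Theorem \ref{Second}.(2), it suffices to treat a unimodular column of length $m\geq3$ over $M_k(A)$. This is a left invertible $mk\times k$ matrix over $A$. By Suslin's theorem \cite{Suslin}, all unimodular columns over $A$ of length $\geq3$ are elementary. Reduce the first column of the matrix, delete the first row and column, and continue. The columns that occur have length at least $mk-k+1\geq3$. After clearing the entries above the diagonal, we have moved the matrix to $(1_k,0,\ldots,0)^T$ by an element of $E_{mk}(A)=E_m(M_k(A))$.

2. By Quillen's theorem \cite[Section 12.3]{MR}, every f.g. projective $U$-module $P$ is stably free. Suppose that $P\oplus U\simeq U^m$ with $m\geq3$. Then $P$ is the kernel of the epimorphism $U^m\ra U$ given by a unimodular column. By statement 1, $P\simeq U^{m-1}$. So free summands can be cancelled one at a time whenever $P$ has rank $\geq2$.

3. By Theorem \ref{St}.(3), $\sr(U/\ga)\leq l+1$. The inequality follows from Theorem \ref{Second}.(1). Over a ring of stable rank 1, all f.g. stably free modules are free. By \cite{St85}, this fails for $U$ when $\Lg$ is not abelian. $\Box$

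\section{The Third Criterion (for Morita equivalence to a domain)}\label{THIRD}

In this section, $R$ is a simple Noetherian ring with infinite centre $K$, and either $\Kdim(R)$ or the global dimension of $R$ is finite. Its quotient ring $Q$ is an $n\times n$ matrix ring over a division ring. For a f.g. module $M$, put $\ell(M)={\rm length}(Q\otimes M)=n\rho(M)$. The map $K_0(R)\ra K_0(Q)\simeq\mathbb Z$ is given by $\ell$.

\begin{theorem}\label{Third}
{\bf (The Third Criterion)} The following conditions on $R$ are equivalent.
\begin{enumerate}
\item $R$ is Morita equivalent to a domain.
\item The map $K_0(R)\ra K_0(Q)$ is onto.
\item ${}_RR\simeq P^{n-1}\oplus P'$ for some uniform projective modules $P$ and $P'$.
\end{enumerate}
They hold whenever $R$ has finite global dimension. Moreover, $R$ is a full matrix ring over a domain iff $[R]\in nK_0(R)$.
\end{theorem}

In particular, if the global dimension is finite, then $R$ contains $n$ orthogonal idempotents that remain primitive in $Q$. The proof uses a sharper form of the First Criterion for simple rings (Proposition \ref{simple}).

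\begin{lemma}\label{torsion}
Let $V$ be a f.g. torsion module and $I$ be a nonzero left ideal. Then $V=Ix$ for some $x\in V$.
\end{lemma}

{\it Proof}. Let $r$ be an integer that exceeds the dimension which is assumed to be finite. Apply Proposition \ref{blocks}, with $\gamma=0$ and no further elements. Since $R$ is simple, $\gb=R$. Put
$$S=R[t_1,\ldots,t_m],\quad L=I[t]\sum_it_ix_i,\quad C=V[t]/L.$$
Then $V\mu_j\subseteq\ini(L)$ for $j=1,\ldots,r$. We need $\lambda\in K^m$ with $C(\lambda)=0$. If $\Kdim(R)<r$, it is given by Proposition \ref{spec}. So suppose that the global dimension is less than $r$. We may assume that $V\neq0$, so that no $\mu_j$ equals 1.

{\em Step 1: $\Ext^i_S(C,S)=0$ for $i<r$.} For each $j$, and each $v$ in a finite generating set of $V$, choose an element of $L$ with leading term $v\mu_j$. Only finitely many monomials occur in these elements. So we can give the variables positive integer weights such that, in each chosen element, the leading monomial has strictly the largest weight.

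Filter $S$ and $C$ by weight. Then ${\rm gr}\,S=S$, and ${\rm gr}\,C$ is a f.g. module killed by $\mu_1,\ldots,\mu_r$. These monomials form a central regular sequence in $S$. By Rees's theorem, $\Ext^i_S({\rm gr}\,C,S)=0$ for $i<r$. A resolution of ${\rm gr}\,C$ by f.g. graded free modules lifts to a filtered free resolution of $C$ \cite[Section 7.6]{MR}. Each term of the dual complex has a filtration that is bounded below. So the dual complex is exact wherever its associated graded complex is. Step 1 follows.

{\em Step 2: Specialization.} The left module $C$ and the right module $\Ext^r_S(C,S)$ are Noetherian. As in Proposition \ref{spec}, choose $\lambda_m\in K$ such that $z=t_m-\lambda_m$ is injective on both. Then
$$\Ext^i_{S/zS}(C/zC,S/zS)\simeq\Ext^i_S(C,S/zS).$$
The right hand side vanishes for $i<r$, by Step 1 and the long exact sequence associated with $0\ra S\stackrel{z}{\ra}S\ra S/zS\ra0$. Repeating the argument, we find $\lambda\in K^m$ with $\Ext^i_R(C(\lambda),R)=0$ for all $i<r$. A nonzero f.g. module $N$ of projective dimension $p<\infty$ has $\Ext^p_R(N,R)\neq0$. Therefore $C(\lambda)=0$. $\Box$

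\begin{proposition}\label{simple}
Let $F$ and $M$ be f.g. modules such that $F$ is projective and $\ell(F)>\ell(M)$. Let $\varphi:F\ra M$ be a homomorphism, and let $M'$ be a submodule with $\varphi(F)+M'=M$. Then $\varphi+\psi$ is an epimorphism for some $\psi:F\ra M'$. In particular, $M$ is an epimorphic image of $F$.
\end{proposition}

{\it Proof}. Put $F'=\varphi^{-1}(M')$. Then $F/F'\simeq M/M'$, and so $\ell(F')>\ell(M')$. It suffices to arrange that $(\varphi+\psi)(F')=M'$.

Choose a $Q$-linear map $Q\otimes F\ra Q\otimes M'$ that is bijective on some submodule $F_1$ of $Q\otimes F'$. By Lemma \ref{clear} and the projectivity of $F$, we may assume that it is induced by a map $\sigma:F\ra M'$. An endomorphism of $F_1$ has only finitely many eigenvalues in $K$. So $\varphi+\alpha\sigma$ maps $F_1$ onto $Q\otimes M'$ for some $\alpha\in K$. Replace $\varphi$ by $\varphi+\alpha\sigma$. This does not change $F'$, and now $M'/\varphi(F')$ is torsion.

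The module $F'\cap\ker\varphi$ is nonzero. Let $N$ be a uniform submodule of it. Project $Q\otimes F$ onto the simple module $Q\otimes N$, embed the latter in $Q$, and clear denominators on the right. This gives a map $\pi:F\ra R$ that is injective on $N$ and has $\ell(\pi(F))=1$. Put $F''=F'\cap\ker\pi$. Then $\ell(F''\oplus N)=\ell(F')$ and $\varphi(N)=0$. Hence $M'/\varphi(F'')$ is torsion.

By Lemma \ref{torsion}, there is $x\in M'$ with $M'=\varphi(F'')+\pi(N)x$. Define $\psi(u)=\pi(u)x$. The map $\varphi+\psi$ agrees with $\varphi$ on $F''$ and with $\psi$ on $N$. So it maps $F'$ onto $M'$. $\Box$

\medskip

{\bf Proof of Theorem \ref{Third}}. $(1\Rightarrow2)$ A domain that is Morita equivalent to $R$ is Noetherian, so it is uniform as a module over itself. The corresponding projective $R$-module has $\ell=1$.

$(2\Rightarrow3)$ Let $c=[F]-[M]$ be an element of $K_0(R)$ with $\ell(c)=1$, where $F$ and $M$ are projective. By Proposition \ref{simple}, $F\simeq M\oplus P$. So $c=[P]$, and $P$ is a uniform projective module. By the same proposition, $P^{n-1}$ is a direct summand of ${}_RR$. Its complement $P'$ has $\ell(P')=1$.

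$(3\Rightarrow1)$ As $R$ is simple, $P$ is a progenerator. As $P$ is uniform and torsionfree, its nonzero endomorphisms are injective. So $\End_R(P)$ is a domain.

If the global dimension is finite, then a uniform left ideal has a finite resolution by f.g. projective modules. The alternating sum of their classes has $\ell=1$, and condition 2 holds.

It remains to prove the last assertion. If $R$ is a full matrix ring over a domain, then the domain is Noetherian, the matrices have size $n$, and $[R]\in nK_0(R)$. Conversely, let $[R]=nc$. For $n=1$ the ring $R$ is a domain, so let $n\geq2$. As above, $c=[P]$ for a uniform progenerator $P$. Hence $R\oplus P^k\simeq P^{n+k}$ for some $k$.

We show that $P$ can be cancelled. Let $F\oplus P\simeq G\oplus P$, where $F$ is f.g. projective and $\ell(F)\geq2$. Then $G$ is isomorphic to the kernel of an epimorphism $(\varphi,\alpha):F\oplus P\ra P$. Apply Proposition \ref{simple} with $M'=\alpha(P)$. Since $F$ is projective, we obtain $\beta:F\ra P$ such that $\varphi'=\varphi+\alpha\beta$ is onto, and so splits. Therefore
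$$G\simeq\ker(\varphi',\alpha)\simeq\ker(\varphi')\oplus P\simeq F.$$
Cancelling $k$ times gives ${}_RR\simeq P^n$. So $R$ is the $n\times n$ matrix ring over the domain $\End_R(P)^{op}$. $\Box$

\end{document}
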